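\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\TT}{\mathbb T}
\newcommand{\D}{\mathcal D}
\newcommand{\cO}{\mathcal O}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\bM}{\mathbf M}
\newcommand{\kk}{\mathbf k}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Nm}{\operatorname{Nm}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Spec}{\operatorname{Spec}}

\begin{document}

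\title{On constant $p$-supports of holonomic $q$-D-modules and $K_2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
M. Kontsevich proposed that the constant supports of holonomic $q$-D-modules at roots of unity are the Lagrangians on which the symbol $\sum\{X_i,P_i\}\in K_2$ is torsion. We prove that on every component of a constant support the \'etale regulator of the symbol vanishes modulo almost all primes, and that all higher quantum periods vanish. Hence the symbol is torsion if the component is unirational, and in general if a case of Bass's finite generation conjecture holds. We also show that the converse is false. Constant supports obey a reciprocity law which forces them to be defined over cyclotomic fields, and this excludes an explicit rational curve with torsion symbol. The converse becomes true if extra components are allowed.
\end{abstract}

\maketitle

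\tableofcontents

\section{Introduction}

When $q$ is a root of unity $\zeta$, the algebra of $q$-difference operators in $r$ variables is finite over its center, the ring of functions on a symplectic torus with coordinates $X_i,P_i$. So a holonomic $q$-D-module has a support in this torus for every $\zeta$, called its $p$-support. P. Etingof \cite{E} proved that it is Lagrangian for almost all $\zeta$, as T. Bitoun \cite{B} had done for D-modules. One would next like to know which Lagrangians occur. For a single $\zeta$ and $r=1$ every curve does, but it is a strong condition on a module that its support be independent of $\zeta$. For D-modules the corresponding condition leads to exact Lagrangians (\cite{K,Do,KF}). For $q$-D-modules, Kontsevich (\cite{K}, Section 6) proposed that it leads to $K_2$-Lagrangians, i.e., subvarieties on which $\sum_i\{X_i,P_i\}$ is torsion in $K_2$. S. Gukov and P. Su{\l}kowski \cite{GS} conjectured the same criterion for plane curves, with quantization understood in terms of WKB expansions. The goal of this paper is to determine to what extent Kontsevich's proposal is correct.

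We first prove a reciprocity law for constant supports: multiplying $\zeta$ by a root of unity of large prime order $p$ moves the support by the Frobenius element at $p$ (Section 2). It follows that each support is defined over a cyclotomic field. As a result, {\it there is a rational $K_2$-Lagrangian curve which is not the constant support of any holonomic module}, whatever the multiplicity (Theorem \ref{counter}).

Then we turn to the necessity of the criterion (Section 3). We show that {\it on every component of a constant support, the class of $\sum_i\{X_i,P_i\}$ in \'etale cohomology modulo $\ell$ vanishes for almost all primes $\ell$} (Theorem \ref{main}). Nothing is assumed about the origin of the module, its multiplicities, or the singularities of its support. The idea is to use two primes. At a root of unity whose order is divisible by $\ell$, the class in question is the Chern class of a line bundle, and varying $q$ equips this bundle with a connection. Constancy of the support under multiplication of $\zeta$ by $p$-th roots of unity forces the $p$-curvature of the connection to vanish. So the bundle is torsion by the rank one case of the Grothendieck--Katz conjecture, and a theorem of Ribet bounds its order independently of $\ell$. The same method shows that the higher terms of the WKB expansion have no periods (Theorem \ref{periods}).

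Finally, we check that every $K_2$-Lagrangian is a component of some constant support (Section 4). Thus for unirational Lagrangians the criterion exactly describes the components of constant supports. For other Lagrangians we fall short of this by one step: to pass from the vanishing of the regulators to torsion in $K_2$ we need a case of Bass's conjecture, which is open.

Several ingredients come from earlier work. We use the $q$-analogs of the theorems of Bernstein and Bitoun from \cite{E}. The arithmetic of curvatures of $q$-difference equations was developed by L. Di Vizio \cite{DV}. Congruences between roots of unity whose ratio has $p$-power order underlie the Habiro ring, and their relation to Frobenius and $K_3$ is the subject of \cite{GSWZ}. The description of the Brauer class of a quantum torus by a symbol is classical (see \cite{Sk} for skein algebras), and our use of it is modeled on Bitoun's splitting theorem \cite{B}. Section 4 is the expected direction of the criterion. Its construction is the Neumann--Zagier gluing \cite{NZ} as quantized by T. Dimofte \cite{Di}, and we include it to show that the results of Sections 2 and 3 are sharp.

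\section{Reciprocity for $p$-supports}

\subsection{Supports at roots of unity}
Let $\kk=\overline\Q$ and $K=\kk(q)$, where $q$ is an indeterminate. ``Almost all'' means all but finitely many. For a commutative ring $R$ with a unit $q$, let $\D_r(R)$ be the $R$-algebra with invertible generators $x_i,T_i$, $1\le i\le r$, such that $T_ix_i=qx_iT_i$ and all other pairs of generators commute. Put $\D_r=\D_r(K)$. A finitely generated $\D_r$-module is {\bf holonomic} if its Gelfand--Kirillov dimension is at most $r$.

If $q$ is specialized to a root of unity $\zeta$ of order $N$, then the center is generated by $X_i^{\pm1},P_i^{\pm1}$, where $X_i=x_i^N$, $P_i=T_i^N$. Using these coordinates, we identify its spectrum for every $\zeta$ with one torus $\TT_r=\mathbb G_m^{2r}$, with symplectic form $\sum d\log X_i\wedge d\log P_i$.

A {\bf model} of a finitely generated $\D_r$-module $M$ is a finitely generated $\D_r(\kk[q^{\pm1}])$-submodule $\bM$ spanning $M$ over $K$. Let $\supp_\zeta M\subset\TT_r$ be the support of $\bM_\zeta:=\bM/(q-\zeta)\bM$, a reduced closed subvariety. It does not depend on the model. Indeed, locally at $\zeta$ any two models are joined by a chain of inclusions $(q-\zeta)\bM\subset\bM'\subset\bM$, and in this situation $\bM_\zeta$ and $\bM'_\zeta$ are extensions of the same two modules. Note also that any finitely generated $\D_r(\kk[q^{\pm1}])$-module has $(q-\zeta)$-torsion for only finitely many $\zeta$, because its torsion submodule is finitely generated. So at almost all $\zeta$ it may be used in place of a model.

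An element of ${\rm Sp}(2r,\Z)$ lifts to an automorphism of $\D_r$ taking generators to monomials, and we may {\bf twist} modules by it. On the center it induces the corresponding automorphism of $\TT_r$, followed by translation by a point of order at most $2$.

\begin{theorem}[\cite{E}, Proposition 3.2, Theorems 3.3 and 3.11]\label{et}
Let $M\ne0$ be holonomic. Then some twist of $M$ is free of finite rank over $K[x_1^{\pm1},\dots,x_r^{\pm1}]$, and $\supp_\zeta M$ is a nonempty Lagrangian subvariety for almost all $\zeta$.
\end{theorem}

\subsection{The Frobenius congruence}
Let $v$ be a place of $\kk$ over a prime $p$, and $\varphi_v\in\Gal(\kk/\Q)$ a Frobenius element at $v$. For a closed subvariety $Y\subset\TT_r$, let $Y_v\subset\TT_r(\overline{\mathbb F}_p)$ be its reduction. Then $(\varphi_vY)_v$ is obtained from $Y_v$ by raising all coordinates to the power $p$. If $Y\not\subset Y'$, then $Y_v\not\subset Y'_v$ for all $v$ over almost all $p$, as one sees by reducing a point of $Y\setminus Y'$.

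\begin{proposition}\label{cong}
Let $M$ be finitely generated and $\zeta$ be a root of unity. Then for almost all primes $p$, all $v\mid p$ and all roots of unity $\eta$ of order $p$,
$$
(\supp_{\zeta\eta}M)_v=(\varphi_v\supp_\zeta M)_v .
$$
\end{proposition}

\begin{proof}
Let $N$ be the order of $\zeta$. Choose a number field $E\ni\zeta$ and a finitely generated $\D_r(\cO_E[q^{\pm1}])$-module $\bM$ without $\cO_E[q^{\pm1}]$-torsion such that $\kk\otimes_{\cO_E}\bM$ is a model of $M$. The module $\bM/(q-\zeta)\bM$ is finite over $\cO_E[X^{\pm1},P^{\pm1}]$, so it has no $p$-torsion for almost all $p$. Take such a $p$ not dividing $N$. Let $O$ be the valuation ring of $v$ in $E(\eta)$, let $\varpi$ be its uniformizer, and put $\bM'=O\otimes_{\cO_E}\bM$.

The sequence $q-\zeta,\varpi$ is regular on $\bM'$. Since $\varpi$ divides $\eta-1$, the sequence $q-\zeta\eta,\varpi$ has the same Koszul homology. So both $\bM'/(q-\zeta)\bM'$ and $\bM'/(q-\zeta\eta)\bM'$ are flat over $O$, and they have the same reduction $\overline\bM$ modulo $\varpi$. The support of an $O$-flat coherent sheaf is the closure of the support of its generic fiber. Hence the support of $\overline\bM$ is $(\supp_\zeta M)_v$ in the coordinates $x_i^N,T_i^N$, and $(\supp_{\zeta\eta}M)_v$ in the coordinates $x_i^{Np},T_i^{Np}$.
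\end{proof}

\begin{corollary}\label{all}
Let $Y\subset\TT_r$ be closed. If one of the inclusions $Y\subset\supp_\zeta M$, $\supp_\zeta M\subset Y$ holds for almost all $\zeta$, then it holds for all $\zeta$.
\end{corollary}

\begin{proof}
Apply Proposition \ref{cong} with large $p$ which split completely in a Galois field of definition of $\supp_\zeta M$.
\end{proof}

\subsection{Constant supports}
Let us say that a holonomic module $M$ has {\bf constant support} if one subvariety of dimension $r$ contains $\supp_\zeta M$ for almost all (hence all) $\zeta$. The closure $\Lambda(M)$ of $\bigcup_\zeta\supp_\zeta M$ is then called the constant support of $M$. We thus allow the support to take finitely many different values. This property is preserved by twists and external products.

\begin{example}\label{blocks}
(i) The module $\D_1/\D_1(x+T^{-1}-1)$ has support $X+P^{-1}=1$ at every $\zeta$. Indeed, $(x+T^{-1})^N=X+P^{-1}$ at $q=\zeta$, so the support lies in this irreducible curve, and equality follows from Theorem \ref{et} and Corollary \ref{all}.

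(ii) The support of $\D_1/\D_1(T^d-q^j)$ at $\zeta$ is the union of the lines $P=u^N$, where $u^d=\zeta^j$. So the direct sum of these modules over $0\le j<d$ has support $P^d=1$ at every $\zeta$.
\end{example}

\begin{theorem}\label{recip}
Let $M$ have constant support $\Lambda$, and $\zeta$ be a root of unity.

(i) For almost all primes $p$, all $v\mid p$ and all $\eta$ of order $p$, we have
$$
\supp_{\zeta\eta}M=\varphi_v\supp_\zeta M .
$$

(ii) The variety $\Lambda$ is Lagrangian and defined over $\Q$, and $\supp_\zeta M$ is a union of its components.

(iii) The variety $\supp_\zeta M$ is defined over a cyclotomic field.
\end{theorem}

\begin{proof}
By Theorem \ref{et}, for large $p$ the variety $\supp_{\zeta\eta}M$ is a Lagrangian union of components of $\Lambda$. So only finitely many varieties occur on the two sides of (i), and distinct ones have distinct reductions for large $p$. Thus (i) follows from Proposition \ref{cong}.

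Let $S=\supp_\zeta M$, and let $E$ be a Galois number field over which $S$ is defined. By (i) and Chebotarev's theorem, for every $g\in\Gal(E/\Q)$ the variety $gS$ is a Lagrangian union of components of $\Lambda$. This gives (ii). If $g,g'$ are conjugate, then they are Frobenius elements at two places over one large prime, so $gS=g'S$ by (i). The elements $g^{-1}g'$ generate the commutator subgroup of $\Gal(E/\Q)$. So $S$ is defined over an abelian extension of $\Q$, and (iii) follows from the Kronecker--Weber theorem.
\end{proof}

\subsection{A $K_2$-Lagrangian which is not a support}
For an irreducible subvariety $L\subset\TT_r$ of dimension $r$, put
$$
\alpha_L=\sum_i\{X_i,P_i\}\in K_2(\kk(L)).
$$
We call $L$ {\bf $K_2$-Lagrangian} if $\alpha_L$ is torsion. Applying $d\log$, we see that such an $L$ is Lagrangian. The standard facts on $K_2$ of fields used below can be found in \cite{W}. In particular, the transfer shows that being torsion can be checked over a finite extension.

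\begin{example}\label{curve}
Let $\lambda^4+\lambda-1=0$, and let $L_\lambda\subset\TT_1$ be the rational curve
$$
X=\frac{t(\lambda-t)}{\lambda-1},\qquad P=\frac{\lambda^2(1-t)}{(\lambda-t)^2}.
$$
Up to sign and inversion, the tame symbols of $\{X,P\}$ at $t=0,1,\lambda,\infty$ are the values of $P$, $X$, $X^2P$, $XP^2$ at these points. The first two values are $1$, and the last two are $\lambda^4/(1-\lambda)=1$. Since $K_2(\kk)=0$, an element of $K_2(\kk(t))$ is determined by its tame symbols. So $L_\lambda$ is $K_2$-Lagrangian.

Substitution shows that on $L_\lambda$ we have
$$
X+P-1-X^2P^2=cXP,\qquad c=\frac{3\lambda-2}{\lambda^2}.
$$
The polynomial $\lambda^4+\lambda-1$ has Galois group $S_4$, and $c\notin\Q$, so $\Q(c)=\Q(\lambda)$. Hence the four curves $L_\lambda$ are distinct. The commutator subgroup of $\Gal(\kk/\Q)$ permutes them transitively, through $A_4$.
\end{example}

\begin{theorem}\label{counter}
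(i) If $M$ has constant support and $\supp_\zeta M$ contains one of the curves $L_\lambda$, then it contains all four.

(ii) Let $d\ge1$. There is no holonomic module $M$ with $\supp_\zeta M=L_\lambda$ for almost all $\zeta$ of order $\equiv1\bmod d$.
\end{theorem}

\begin{proof}
Part (i) follows from Theorem \ref{recip}(iii). If $M$ is as in (ii), then Proposition \ref{cong} gives $\varphi_vL_\lambda=L_\lambda$ for all $v$ over almost all $p\equiv1\bmod d$. So $L_\lambda$ is fixed by $\Gal(\kk/\Q(\mu_d))$. This group contains the commutator subgroup, a contradiction.
\end{proof}

\begin{remark}
Part (ii) remains true for modules over $\mathbb C(q)$. Indeed, after a twist such a module is given by matrices, whose coefficients lie in a finitely generated $\kk$-algebra. At the roots of unity in question, the characteristic polynomial of $T^N$ has coefficients in $\kk[X^{\pm1}]$, since the support is defined over $\kk$. So it is unchanged when we specialize the coefficients to $\kk$.
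\end{remark}

\section{The symbol on a constant support}

In this section $M\neq 0$ has constant support $\Lambda$, and $L$ is a component of $\Lambda$.

\subsection{The determinant line bundle}\label{det}
A twist changes the symbols of the components by elements killed by $2$, which will not matter. So by Theorem \ref{et} we may assume that $M=K[x^{\pm1}]^n$. Then $T_i$ is the substitution $x_i\mapsto qx_i$ followed by a matrix $a_i\in GL_n(\kk[q^{\pm1},f^{-1}][x^{\pm1}])$, where $0\ne f\in\kk[q]$. Call $\zeta$ {\bf good} if $f(\zeta)\ne0$. At a good $\zeta$ the support is the joint spectrum of the commuting matrices $C_i=T_i^N$, so it is finite over the torus with coordinates $X_i$.

By Theorem \ref{recip}, every component of $\Lambda$ occurs at a good $\zeta$. So there is a dense affine open subset $B$ of the $X$-torus, defined over $\Q$, whose preimage $\Lambda_B\subset\Lambda$ is finite and \'etale over $B$. Put $U=L\cap\Lambda_B$. Fix a Galois number field $E$ over which $f$, the $a_i$ and the components of $\Lambda_B$ are defined. We take $E$ so large that each of these components has a smooth projective compactification with a rational point and geometrically irreducible boundary divisors.

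Let $\zeta$ be a good root of unity of order $N$ with $L\subset\supp_\zeta M$. Until Subsection \ref{reg} we fix $\zeta$ and work over $E(\zeta)$. Let $U_N\to U$ be the $\mu_N^r$-torsor given by $x_i^N=X_i$. The module $\cO(U_N)^n$ carries semilinear operators $T_i$ and linear operators $C_i$. Its support over $\cO(U)[C_1^{\pm1},\dots,C_r^{\pm1}]$ lies in $U\times_B\Lambda_B$, where the diagonal is open and closed. Therefore
\begin{equation}\label{split}
\cO(U_N)^n=V'\oplus V'',
\end{equation}
where the $C_i-P_i$ are nilpotent on $V'$, and the joint eigenvalues on $V''$ are other points of the fibers of $\Lambda_B\to B$. The operators $T_i$ preserve $V'$, so it has constant rank $m$, with $1\le m\le n$. On the line bundle $\cL=\wedge^mV'$ we get commuting semilinear operators $t_i$ with $t_i^N=P_i^m$.

Let $\alpha_N=\sum_i(X_i)\cup(P_i)\in H^2(U,\mu_N^{\otimes2})$, where $(h)$ is the Kummer class of a unit $h$ and cohomology is \'etale. We use $\zeta$ to identify $\mu_N^{\otimes2}$ with $\mu_N$.

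\begin{lemma}\label{chern}
There is $\cN\in\Pic U$ whose Chern class in $H^2(U,\mu_N)$ is $\pm m\alpha_N$. If $\cL$ is torsion in $\Pic U_N$, then $\cN$ is torsion.
\end{lemma}

\begin{proof}
Let $\widetilde U\to U$ be the torsor under $G=\mu_N^{2r}$ given by $x_i^N=X_i$, $y_i^N=P_i^m$, and let $\widetilde\cL$ be the pullback of $\cL$. The operators $u_i=y_i^{-1}t_i$ on $\widetilde\cL$ commute and satisfy $u_i^N=1$. The deck transformations $\rho_i:y_i\mapsto\zeta y_i$ also act on $\widetilde\cL$, and $\rho_iu_j\rho_i^{-1}=\zeta^{-\delta_{ij}}u_j$. So the Heisenberg extension $\widetilde G$ of $G$ by $\mu_N$ acts on $\widetilde\cL$, with $\mu_N$ acting by scalars. Hence $\widetilde\cL^{\otimes N}$ descends to a line bundle $\cN$ on $U$, and the $\mu_N$-gerbe $[\widetilde U/\widetilde G]\to U$ is the gerbe of $N$-th roots of $\cN$. Thus the Chern class of $\cN$ is, up to sign, the pullback of the class of the extension $\widetilde G$. This pullback is $\pm\sum(X_i)\cup(P_i^m)$. The last claim follows by taking the norm from $\widetilde U$ to $U$.
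\end{proof}

\subsection{The WKB expansion}
Let $O$ be the ring of $\Sigma$-integers of $E(\zeta)$, where $\Sigma$ is a large finite set of rational primes. We require that $O$ be \'etale over $\Z$, that $2Nf(\zeta)\in O^\times$, and that $a_i\in GL_n(O[q^{\pm1},f^{-1}][x^{\pm1}])$. We also require that $B$ extend to an affine open subscheme $\mathcal B$ of the $X$-torus over $\Z[\Sigma^{-1}]$, over which the closure $\mathcal S$ of $\Lambda_B$ is finite and \'etale. This gives a model $\Spec R$ of $U_N$ which is \'etale over $O[x^{\pm1}]$, and \eqref{split} holds over $R$. The derivations $\theta_i=x_i\partial/\partial x_i$ act on $R$.

Write $q^N=1+\varepsilon$, so that $O[[q-\zeta]]=O[[\varepsilon]]$. By \'etaleness, the substitution $x_i\mapsto(1+\varepsilon)x_i$ extends uniquely to an automorphism $\sigma_i$ of $R[[\varepsilon]]$ which is the identity modulo $\varepsilon$. So $\Theta_i:=T_i^N$ are commuting $\sigma_i$-semilinear operators on $R[[\varepsilon]]^n$, equal to $C_i$ modulo $\varepsilon$.

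\begin{lemma}\label{hensel}
The projector onto $V'$ lifts to an idempotent $e\in{\rm Mat}_n(R[[\varepsilon]])$ commuting with all $\Theta_i$.
\end{lemma}

\begin{proof}
The group $\Z^r$ acts $R$-linearly on $W={\rm Hom}(V',V'')\oplus{\rm Hom}(V'',V')$, through conjugation by the $C_i$. The joint eigenvalue $(1,\dots,1)$ occurs in no fiber of $W$. So the annihilator of $W$ and the augmentation ideal generate the unit ideal of $R[\Z^r]$, and $H^1(\Z^r,W)=0$.

Suppose that an idempotent lift $e$ commutes with the $\Theta_i$ modulo $\varepsilon^j$, $j\ge1$. Then $\gamma\mapsto\varepsilon^{-j}(\Theta^\gamma e\Theta^{-\gamma}-e)\bmod\varepsilon$ is a $1$-cocycle of $\Z^r$. It takes values in $W$, since both terms are idempotents. So it is the coboundary of some $w\in W$. An idempotent congruent to $e-\varepsilon^jw$ modulo $\varepsilon^{j+1}$ then commutes with the $\Theta_i$ modulo $\varepsilon^{j+1}$. It remains to pass to the limit.
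\end{proof}

Let $\Spec R'\subset\Spec R$ be a dense affine open subset on which $\cL$ is trivial. Choose a generator $b$ of $\wedge^m({\rm Im}\,e)$ over $R'[[\varepsilon]]$, and write
$$
\Theta_ib=\lambda_ib,\qquad\lambda_i=P_i^m(1+\varepsilon v_i+\cdots),\quad v_i\in R'.
$$
Put $\hbar=\log(1+\varepsilon)$, so that $\sigma_i=\exp(\hbar\theta_i)$ over $\Q$. Define the {\bf WKB forms} $\omega_j$ by
\begin{equation}\label{wkb}
\sum_{j\ge0}\hbar^j\omega_j=\sum_i\left(\frac{\hbar\theta_i}{\exp(\hbar\theta_i)-1}\log\lambda_i\right)\frac{dx_i}{x_i}.
\end{equation}
Thus $\psi=\exp(\sum_j\hbar^{j-1}\int\omega_j)$ is the formal solution of $\sigma_i\psi=\lambda_i\psi$. The form $\omega_0=m\sum\log P_i\,dx_i/x_i$ is multivalued, but for $j\ge1$ the forms $\omega_j$ are regular on $\Spec(R'\otimes\Q)$. Their periods are the {\bf quantum periods} of $M$ along $L$ at $\zeta$. For example,
\begin{equation}\label{om1}
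\omega_1=\sum_i\Big(v_i-\frac m2\,\theta_i\log P_i\Big)\frac{dx_i}{x_i}.
\end{equation}

\begin{lemma}\label{conn}
The forms $\omega_j$ are closed, and the rule $\nabla b=\omega_1b$ defines an integrable connection on $\cL$ over the whole of $U_N$.
\end{lemma}

\begin{proof}
Since the $\Theta_i$ commute, $(\sigma_l-1)\log\lambda_i$ is symmetric in $i,l$. Applying the operator $\frac{\hbar\theta_i}{\sigma_i-1}\cdot\frac{\hbar\theta_l}{\sigma_l-1}$, we find that \eqref{wkb} is closed. Replacing $b$ by $hb$ multiplies $\lambda_i$ by $\sigma_i(h)/h$, and so adds $\hbar\,d\log h$ to \eqref{wkb}. Hence $\omega_1$ transforms as a connection form. The open sets $\Spec R'$ cover $U_N$, so the lemma follows.
\end{proof}

\subsection{Specialization at $\zeta\eta$}
Let $\mathfrak p$ be a prime of $O$ over $p$, and let $A_0$ be the $\mathfrak p$-adic completion of $R'$. Let $\eta$ have order $p$, and put
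$$
A=A_0\otimes_{\Z_p}\Z_p[\eta],\qquad\pi=\eta^N-1.
$$
The ring $A$ is $\pi$-adically complete and $\pi$-torsion-free, and $A/\pi A=A_0/pA_0$ is reduced. The substitution $\varepsilon=\pi$, i.e., $q=\zeta\eta$, gives a homomorphism $R'[[\varepsilon]]\to A$. Under it $\sigma_i$ becomes an automorphism of $A$ with $\sigma_i^p=1$. Put
$$
\Nm_i(y)=\prod_{a=0}^{p-1}\sigma_i^a(y).
$$
The group $\Gal(\Q_p(\eta)/\Q_p)$ acts on $A$ with invariants $A_0$, and it conjugates $\sigma_i$ to its powers. So $\Nm_i$ commutes with this action and maps $A_0$ to itself.

The next lemma is where constancy of the support at the roots $\zeta\eta$ is used.

\begin{lemma}\label{unram}
We have $\Nm_i(\lambda_i)\in A_0$.
\end{lemma}

\begin{proof}
Since $\mathcal B$ and $\mathcal S$ are defined over $\Z[\Sigma^{-1}]$, they are preserved modulo $p$ by raising the coordinates to the power $p$. So the functions $x_l^{Np}$ define a map $\Spec A_0\to\mathcal B$, and modulo $p$ the functions $P_l^p$ lift it to $\mathcal S$. As $\mathcal S$ is \'etale over $\mathcal B$, this lift extends uniquely to $\Spec A_0$. Let $P'_l\in A_0$ be its coordinates.

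The operators $\Theta_l^p$ on $A^n$ are linear. They are obtained by base change from the matrices $T_l^{Np}$ at $q=\zeta\eta$. Since $\supp_{\zeta\eta}M\subset\Lambda$, their joint spectrum lies in $\Spec A\times_{\mathcal B}\mathcal S$, in which the section $P'$ is open and closed. Decompose the direct summand $eA^n$ accordingly. Modulo $\pi$, the operators $\Theta_l^p-P'_l$ equal $(C_l-P_l)^p$, so they are nilpotent on it. Hence the part of $eA^n$ lying over the complement of the section vanishes, by Nakayama's lemma. So $\Theta_i^p-P_i'$ is nilpotent on $eA^n$. Taking determinants over the reduced ring $A$, we get $\Nm_i(\lambda_i)=(P_i')^m$.
\end{proof}

\begin{lemma}\label{norm}
For $y\in A$ and $j\ge1$,
$$
\Nm_i(1+\pi^jy)\equiv1+\pi^{j+p-1}(\theta_i^{p-1}y-y)+\pi^{jp}y^p\pmod{\pi^{j+p}}.
$$
\end{lemma}

\begin{proof}
Write $\sigma_i=1+\pi D$. Modulo $\pi$, the operator $D$ is a derivation which agrees with $\theta_i$ on the $x_l$, so it equals $\theta_i$. Since $p\equiv-\pi^{p-1}\bmod\pi^p$, we get
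$$
\Tr:=\sum_{a=0}^{p-1}\sigma_i^a=\sum_{s=1}^p\binom ps\pi^{s-1}D^{s-1}\equiv\pi^{p-1}(\theta_i^{p-1}-1)\pmod{\pi^p}.
$$
Now $\Nm_i(1+\pi^jy)=\sum_{s=0}^p\pi^{js}e_s$, where $e_s$ are the elementary symmetric functions of the $\sigma_i^a(y)$. For $0<s<p$, the group $\Z/p$ acts freely on its $s$-element subsets, so $e_s$ lies in the image of $\Tr$. Hence the terms with $1<s<p$ vanish modulo $\pi^{j+p}$. Finally, $e_1=\Tr(y)$ and $e_p\equiv y^p\bmod\pi$.
\end{proof}

\subsection{Vanishing of quantum periods}
We will use the following case of the Grothendieck--Katz conjecture.

\begin{theorem}[\cite{CC}; \cite{An}; \cite{Bo}, Theorem 2.9]\label{gk}
Consider an integrable connection on a principal $\mathbb G_m$-bundle or $\mathbb G_a$-bundle over a smooth variety over a number field. If its $p$-curvature vanishes at almost all primes, then it becomes trivial on a finite \'etale cover.
\end{theorem}

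Let $\omega=\sum w_i\,dx_i/x_i$ be closed. Since $\theta_i^p=\theta_i$ in characteristic $p$, the $p$-curvature of $d+\omega$ has components $w_i^p+\theta_i^{p-1}w_i-w_i$ in the case of $\mathbb G_m$, and $\theta_i^{p-1}w_i-w_i$ in the case of $\mathbb G_a$. In the latter case the conclusion says that $\omega$ is exact.

\begin{theorem}\label{periods}
(i) The connection $(\cL,\nabla)$ has finite order. In particular, $\cL$ is torsion in $\Pic U_N$, and $\omega_1$ is a rational multiple of $d\log h$ for a unit $h$.

(ii) The forms $\omega_j$ are exact for all $j\ge2$.
\end{theorem}

\begin{proof}
(i) In $A$ we have $\lambda_i/P_i^m=1+\pi y$ with $y\equiv v_i\bmod\pi$. By Lemma \ref{norm},
$$
\Nm_i(\lambda_i/P_i^m)-1\equiv\pi^p(v_i^p+\theta_i^{p-1}v_i-v_i)\pmod{\pi^{p+1}}.
$$
By Lemma \ref{unram}, the left side lies in $A_0$. The $\pi$-adic order of a nonzero element of $A_0$ is divisible by $p-1$, and $p>2$. So the left side is divisible by $\pi^{p+1}$, and
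$$
v_i^p+\theta_i^{p-1}v_i-v_i\equiv0\pmod{\mathfrak p}.
$$
This expression is $\mathbb F_p$-linear in $v_i$, and it vanishes on logarithmic derivatives. So by \eqref{om1} the $p$-curvature of $\nabla$ is zero for almost all $\mathfrak p$, and Theorem \ref{gk} applies.

(ii) We first cancel the leading term. Let $\lambda_i^*$ be the result of the substitution $1+\varepsilon\mapsto(1+\varepsilon)^2$ in $\lambda_i$, and put
$$
\nu_i=\frac{(\lambda_i^*)^2}{\lambda_i\,\sigma_i(\lambda_i)}\in1+\varepsilon R'[[\varepsilon]].
$$
The image of $\lambda_i^*$ in $A$ is a Galois conjugate of the image of $\lambda_i$. So $\Nm_i(\nu_i)=1$ by Lemma \ref{unram}. Define forms $\omega_j(\nu)$ by \eqref{wkb}, with $\lambda_i$ replaced by $\nu_i$ and the operator replaced by $2\hbar\theta_i/(\exp(2\hbar\theta_i)-1)$. Then
$$
\omega_j(\nu)=2(2^j-1)\,\omega_j .
$$
So it suffices to show that $\omega_j(\nu)$ is exact for $j\ge2$.

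We may replace $\nu$ by a positive power. We may also multiply $\nu_i$ by $\sigma_i^2(h)/h$ for $h\in R'[[\varepsilon]]^\times$, enlarging $\Sigma$ if necessary. This preserves the equalities $\Nm_i(\nu_i)=1$ and adds $2\hbar\,d\log h$ to $\sum\hbar^j\omega_j(\nu)$, so for $j\ge2$ it changes $\omega_j(\nu)$ by an exact form. By (i), we can arrange in this way that $\omega_1(\nu)=0$.

Suppose that $j\ge2$ and the forms preceding $\omega_j(\nu)=\sum w_i\,dx_i/x_i$ vanish. Then $\nu_i\equiv1+\varepsilon^jw_i\bmod\varepsilon^{j+1}$. Since $jp\ge j+p$, Lemma \ref{norm} gives $\theta_i^{p-1}w_i\equiv w_i$ modulo almost all $\mathfrak p$. By Theorem \ref{gk}, $\omega_j(\nu)=dg$ for a regular function $g$. Taking $h=1-\varepsilon^{j-1}g/2$, we make $\omega_j(\nu)$ vanish, and we continue by induction.
\end{proof}

\subsection{Vanishing of regulators}\label{reg}
Now we let $\zeta$ vary, and regard $U$ as a variety over $E$.

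\begin{lemma}\label{ribet}
There is a positive integer which kills the torsion subgroup of $\Pic U_{E(\zeta)}$ for every root of unity $\zeta$.
\end{lemma}

\begin{proof}
Let $\overline U$ be the compactification chosen in Subsection \ref{det}. By Ribet's theorem \cite{R}, an abelian variety over $E$ has only finitely many torsion points over $E(\mu_\infty)$. So the torsion subgroup of $\Pic\overline U_{E(\mu_\infty)}$ is finite, say of exponent $c$. Lift a torsion element of $\Pic U_{E(\zeta)}$ to $y\in\Pic\overline U_{E(\zeta)}$. A multiple of $y$ is a combination of boundary divisors. Hence $gy-y$ is torsion for all $g\in\Gal(E(\zeta)/E)$, so $cy$ is invariant. As $\overline U$ has a rational point, $cy$ comes from $\Pic\overline U_E$, and its image in $\Pic U_E$ is torsion. The latter group is finitely generated by the Mordell--Weil and N\'eron--Severi theorems, which proves the lemma.
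\end{proof}

Let $\mathcal U$ be a smooth model of $U$ over a ring of $\Sigma$-integers of $E$, with geometrically integral fibers, on which $X_i,P_i$ are units. Let $\Gamma\subset K_2(E(U))$ be the subgroup of elements with trivial tame symbol at every prime divisor of $\mathcal U$. Consider the condition
\begin{equation}\tag{B}
\Gamma\text{ is finitely generated modulo torsion.}
\end{equation}
The group $\Gamma$ is a quotient of the motivic cohomology group $H^2(\mathcal U,\Z(2))$. So (B) is a case of the motivic form of Bass's conjecture (see \cite{Ka}).

\begin{theorem}\label{main}
Let $L$ be a component of the constant support of a holonomic $\D_r$-module. Then:

(i) $\sum_i(X_i)\cup(P_i)=0$ in $H^2(U_E,\mu_\ell^{\otimes2})$ for almost all primes $\ell$;

(ii) the tame symbol of $\alpha_L$ at every divisorial valuation of $\kk(L)$ is a root of unity;

(iii) $L$ is $K_2$-Lagrangian if it is unirational, or if {\rm(B)} holds.
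\end{theorem}

\begin{proof}
(i) Choose a good $\zeta_0$ with $L\subset\supp_{\zeta_0}M$. Let $\ell$ be a large prime, and let $\zeta$ be the product of $\zeta_0$ and a root of unity of order $\ell$. Then $\zeta$ is good, and by Theorem \ref{recip} its support contains a Galois conjugate $L'$ of $L$. Let $U'=L'\cap\Lambda_B$.

Apply Lemma \ref{chern}, Theorem \ref{periods}(i) and Lemma \ref{ribet} to $L'$ and $\zeta$. We find that $\alpha_N\in H^2(U'_{E(\zeta)},\mu_N^{\otimes2})$ is killed by a positive integer independent of $\ell$; here we use that $m\le n$ and that $L$ has finitely many conjugates. So for large $\ell$ the image of $\alpha_N$ in $H^2(U'_{E(\zeta)},\mu_\ell^{\otimes2})$ is zero. The degree $[E(\zeta):E]$ is prime to $\ell$, so by corestriction the class vanishes already on $U'_E$. Finally, $E/\Q$ is Galois, so $U'_E$ and $U_E$ are isomorphic as schemes, compatibly with the functions $X_i,P_i$.

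(ii) Let $\alpha=\sum\{X_i,P_i\}\in K_2(E(U))$. The group $H^0(U,\mathcal K_2)$ consists of the elements of $K_2(E(U))$ with trivial tame symbols on $U$. By a consequence of the Merkurjev--Suslin theorem (\cite{Su}, Section 4), the natural map
$$
H^0(U,\mathcal K_2)/\ell\to H^2(U,\mu_\ell^{\otimes2})
$$
is injective. So for almost all $\ell$ we have
\begin{equation}\label{div}
\alpha=\ell\beta_\ell,\qquad\beta_\ell\in H^0(U,\mathcal K_2).
\end{equation}
Thus each tame symbol of $\alpha$ is an $\ell$-th power, for almost all $\ell$, in a fixed finitely generated field. The multiplicative group of such a field is free modulo torsion, which gives (ii).

(iii) If $L$ is unirational, then $E(U)$ has a finite extension $E_1(t_1,\dots,t_r)$, where $E_1$ is a number field. By Milnor's split exact sequence, $K_2(E_1(t_1,\dots,t_r))$ is a direct sum of the torsion group $K_2(E_1)$ and multiplicative groups of finitely generated fields. So it is free modulo torsion, and \eqref{div} shows that $\alpha$ is torsion.

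Now assume (B). The tame symbol of $\beta_\ell$ along the fiber of $\mathcal U$ over a prime $\mathfrak p$ is an $\ell$-th root of unity. Since the fiber is geometrically integral, it lies in the residue field $\kappa(\mathfrak p)$. The group $K_2(E)$ is torsion and surjects onto $\bigoplus_{\mathfrak p}\kappa(\mathfrak p)^\times$. So after changing $\beta_\ell$ by a torsion element we may assume that $\beta_\ell\in\Gamma$. Then $\alpha$ is divisible by almost all primes in the finitely generated group $\Gamma/{\rm torsion}$. Hence $\alpha$ is torsion.
\end{proof}

\begin{example}
For $r=1$, part (ii) says that the roots of the edge polynomials of the Newton polygon of $L$ are roots of unity. Part (iii) settles unconditionally the case of curves of geometric genus $0$.
\end{example}

\section{Constant supports with a prescribed component}

\subsection{Removing a variable}
Denote the last generators of $\D_{r+1}$ by $x,T$ and the last coordinates on $\TT_{r+1}$ by $X,P$. Let ${\rm pr}:\TT_{r+1}\to\TT_r\times\mathbb G_m$ forget $X$.

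\begin{lemma}\label{reduce}
Let $M$ be a holonomic $\D_{r+1}$-module with constant support. Let $Z$ be an irreducible subvariety contained in all its supports, on which $P$ is not constant, and put $Y=\overline{{\rm pr}(Z)}$. Then there is a holonomic $\D_r$-module $M'$ with constant support such that $\supp_\zeta M'\supset\{y:(y,1)\in Y\}$ for all $\zeta$.
\end{lemma}

\begin{proof}
Let $d$ be the largest integer such that $P$ is a $d$-th power in $\kk(Y)$. Let $\bM$ be a model of $M$, and let $\bM^1$ be the submodule over $\mathcal A=\D_r(\kk[q^{\pm1}])[T^{\pm1}]$ spanned by a finite set of generators of $\bM$. Put
$$
\bM^0=\sum_{i=0}^{d-1}x^i\bM^1,\qquad M^0=K\bM^0,\qquad M'=M^0/(T-1)M^0.
$$

First we check that $M'$ is holonomic. Let $M^t\subset M^0$ be the submodule of elements killed by a power of $T-1$. The sum $\sum_ix^iM^t\subset M$ is direct, as its terms have different eigenvalues of $T$. So $M^t$ has Gelfand--Kirillov dimension at most $r$. The same bound holds for the cokernel of the injective endomorphism $T-1$ of $M^0/M^t$ (\cite{KL}, Proposition 5.1), and hence for $M'$.

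Next we show that $\bM^0_\zeta\to\bM_\zeta$ is injective for almost all $\zeta$. Put $F_j=\sum_{i=0}^jx^i\bM^0$ and $F=\bigcup_j F_j$. As a $\kk[q^{\pm1}]$-module, $F_j/F_{j-1}$ is the quotient of $\bM^0$ by the $\mathcal A$-submodule $\{u:x^ju\in F_{j-1}\}$. These submodules increase with $j$, so they stabilize. Also $\bM=\bigcup_jx^{-j}F$, and each $x^{-j}F/x^{1-j}F$ is isomorphic to $F/xF$, a quotient of $\bM^0$. So $\bM/\bM^0$ has a filtration whose quotients are among finitely many finitely generated $\mathcal A$-modules. Hence it has no $(q-\zeta)$-torsion for almost all $\zeta$, as required.

For almost all $\zeta$, then, $\supp_\zeta M'$ is the support of $\bM^0_\zeta/(T-1)\bM_\zeta^0$, and it lies in the slice $P=1$ of $\overline{{\rm pr}(\Lambda(M))}$. This slice has dimension at most $r$. Indeed, a component of $\Lambda(M)$ on which $P$ is constant is stable under scaling of $X$, being Lagrangian, so its image has dimension $r$. For the other components, the equation $P=1$ lowers the dimension. Thus $M'$ has constant support.

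It remains to bound the support from below. Let $V\subset\bM_\zeta^0$ be the image of $\bM^1$, viewed as a module over $\cO(\TT_r)[T^{\pm1}]$. The support of $x^iV$ is obtained from that of $V$ by multiplying $T$ by $\zeta^i$. These modules span $\bM_\zeta$, so their supports cover $Y_N=\{(y,T):(y,T^N)\in Y\}$. The variety $Y_N$ has at most $d$ components, which are permuted cyclically by $\zeta$. Hence the support of $V$ contains one of them, and the support of $\bM^0_\zeta$ contains all of them. Setting $T=1$ and using Nakayama's lemma, we get the desired inclusion for almost all $\zeta$. By Corollary \ref{all} it holds for all $\zeta$.
\end{proof}

\subsection{Presentations of the symbol}
Let $L\subset\TT_r$ be $K_2$-Lagrangian, and let $F$ be an algebraic closure of $\kk(L)$.

\begin{lemma}\label{pres}
There are $z_j,w_j\in F^\times$, $1\le j\le s$, with $z_j+w_j=1$, such that:

(i) $\sum X_i\wedge P_i+\sum z_j\wedge w_j=0$ in $\wedge^2(F^\times\otimes\Q)$;

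(ii) if $\delta$ is a homomorphism from the group generated by $-1,X_i,P_i,z_j,w_j$ to the additive group $F$, such that $\delta(X_i)=\delta(P_i)=0$ and $z_j\delta(z_j)+w_j\delta(w_j)=0$ for all $i,j$, then $\delta=0$.
\end{lemma}

\begin{proof}
The group $K_2(F)$ is torsion-free, so $\alpha_L$ vanishes in it, and Matsumoto's theorem gives pairs satisfying (i). Property (i) is preserved if we add two pairs $(u,1-u)$, $(1-u,u)$. We use this freedom to achieve (ii).

Let $z$ be one of the original $z_j$. Choose a polynomial $h$ over $\Z$ with $h(X,P,z)=0$ and $\partial_zh(X,P,z)\ne0$. Write $h(X,P,z)=t_1+\dots+t_l$, where each $t_a$ is a monomial in $X,P,z$ with coefficient $\pm1$, and let $c_a=t_1+\dots+t_a$. Whenever $c_{a-1},c_a\ne0$, add the two pairs with $u=c_{a-1}/c_a$. Do this for all the original $z_j$.

Now every nonzero $c_a$ lies in our group. Given $\delta$ as in (ii), put $D(y)=y\delta(y)$ and $D(0)=0$. Then $D(c_a)=D(c_{a-1})+D(t_a)$. This follows from the relation for $(u,1-u)$ if $c_{a-1},c_a\ne0$, and from $\delta(-1)=0$ otherwise. Summing over $a$, we get $0=\sum D(t_a)=z\,\partial_zh(X,P,z)\,\delta(z)$. So $\delta$ kills $z$, and hence also $1-z$, all $t_a$, all nonzero $c_a$ and the added pairs.
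\end{proof}

\subsection{The criterion}

\begin{theorem}\label{exist}
If $L\subset\TT_r$ is $K_2$-Lagrangian, then there is a holonomic module $M$ with constant support such that $L\subset\supp_\zeta M$ for all $\zeta$.
\end{theorem}

\begin{proof}
Take $z_j,w_j$ from Lemma \ref{pres}. Denote the last coordinates on $\TT_{r+s}$ by $Z_j,W_j$, and consider the point $\xi_0=(X,P,z,w)\in\TT_{r+s}(F)$. Let $\mathfrak t$ be the rational Lie algebra of $\TT_{r+s}$, and $\mathfrak a\subset\mathfrak t$ the annihilator of the characters whose value at $\xi_0$ is a root of unity. Let $H\subset\mathfrak t_F$ be the isotropic subspace given in logarithmic coordinates by
$$
\delta X_i=\delta P_i=0,\qquad z_j\,\delta Z_j+w_j\,\delta W_j=0.
$$
Lemma \ref{pres} says that $\mathfrak a$ is isotropic and $\mathfrak a_F\cap H=0$. Rational points are Zariski dense in the Lagrangian Grassmannian of $\mathfrak a^\perp/\mathfrak a$. So there is a rational Lagrangian subspace $\mathfrak s\supset\mathfrak a$ with $\mathfrak s_F\cap H=0$.

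For even $d$, let $S\subset\TT_{r+s}$ be the subgroup on which $\chi^d=1$ for all characters $\chi$ vanishing on $\mathfrak s$. Choose $d$ so that $\xi_0\in S(F)$. The group $S$ contains all points of order $2$. So a twist of an external product of modules from Example \ref{blocks}(ii) has support $S$ at every $\zeta$. Take its external product with $s$ copies of the module from Example \ref{blocks}(i). We get a module with support $S\times\Pi$ at every $\zeta$, where $\Pi\subset\TT_s$ is given by $Z'_j+(W_j')^{-1}=1$. This smooth Lagrangian contains the point $\xi=(\xi_0;z,w^{-1})$.

Now change the last $2s$ pairs of coordinates to
$$
(Z_j,\,W_jW_j'),\qquad(W_j',\,Z_j/Z_j').
$$
The same formulas define a twist of $\D_{r+2s}$. It introduces no signs in the center, because each new generator is a product of commuting old ones. The new coordinates $P_{r+1},\dots,P_{r+2s}$ equal $1$ at $\xi$. Their Hamiltonian vector fields span the space of vectors with
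$$
\delta X_i=\delta P_i=0\ \ (i\le r),\qquad\delta Z'_j=\delta Z_j,\qquad\delta W_j'=-\delta W_j.
$$
Such a vector is tangent to $S\times\Pi$ at $\xi$ only if its first part lies in $\mathfrak s_F\cap H=0$. Since $S\times\Pi$ is Lagrangian, the restrictions of $dP_{r+1},\dots,dP_{r+2s}$ to it are linearly independent at $\xi$.

Thus for $0\le j\le2s$ the locus $P_{r+j+1}=\dots=P_{r+2s}=1$ in $S\times\Pi$ is smooth at $\xi$. Take its component through $\xi$, and let $L_j$ be the closure of the image of this component in $\TT_{r+j}$. For $j\ge1$ the function $P_{r+j}$ is not constant on $L_j$, and $L_{j-1}\times\{1\}\subset\overline{{\rm pr}(L_j)}$. Applying Lemma \ref{reduce} $2s$ times, we obtain a holonomic $\D_r$-module with constant support, all of whose supports contain $L_0$. The image of $\xi$ in $\TT_r$ is the generic point of $L$, so $L\subset L_0$.
\end{proof}

Combining Theorems \ref{main} and \ref{exist}, we arrive at the following form of Kontsevich's criterion.

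\begin{corollary}\label{crit}
An irreducible unirational subvariety of $\TT_r$ of dimension $r$ is a component of the constant support of a holonomic $q$-D-module if and only if it is $K_2$-Lagrangian. If the motivic Bass conjecture holds, the same is true for all irreducible subvarieties of dimension $r$.
\end{corollary}

\begin{remark}
1. By Theorem \ref{counter}, the words ``a component of'' cannot be removed from Corollary \ref{crit}, even for rational curves. We do not know which $K_2$-Lagrangians defined over cyclotomic fields are entire supports.

2. Theorem \ref{periods} says nothing about the periods of the leading form $\omega_0$, which give the archimedean regulator of $\alpha_L$ appearing in \cite{GS}. It would be interesting to prove directly, without (B), that this regulator is torsion on a constant support.
\end{remark}

\end{document}
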